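# The spectral radius of a random matrix with heavy-tailed independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_n$ be an $n\times n$ matrix with i.i.d., suitably centred entries whose tail is asymptotic to $ct^{-\alpha}$. For $0<\alpha<2$ we prove that its spectral radius is asymptotic to $(cn\log n)^{1/\alpha}$. This confirms a prediction of Bordenave, Caputo, Chafaï and Tikhomirov and identifies the constant. For $\alpha=2$ the radius exceeds the central limit scale $\sqrt{cn\log n}$ by the factor $(1+1/\sqrt2)^{1/2}$. No density or symmetry is assumed.

## 1. Introduction

Let $X_n$ have i.i.d. complex entries distributed as $\xi$, and let $\rho$ denote the spectral radius.

**Previous results.** If $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, then $\rho(X_n)/\sqrt n\to1$ in probability. This is due to Bordenave, Chafaï and García-Zelada [5], after work under stronger moment assumptions [1, 4, 9].

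For tail index $\alpha<2$, Bordenave, Caputo and Chafaï [3] proved, under density and angular assumptions, that the limiting eigenvalue distribution has unbounded support. Hence $\rho(X_n)/n^{1/\alpha}\to\infty$, with no rate. Bordenave, Caputo, Chafaï and Tikhomirov [4, §1] predicted the order $n^{1/\alpha}(\log n)^{1/\alpha+o(1)}$, and the heavy-tailed spectral edge is listed as an open problem in [5, §1.1.7]. Recent work [8, 10] determines the radius for a different model, in which each row is normalized. For $X_n$ itself, [10, §2.4] records only the divergence above.

**New results.**

**Theorem 1.** Let $0<\alpha\le2$ and $\mathbb P(|\xi|>t)\sim ct^{-\alpha}$ with $c>0$. If $\alpha>1$, assume $\mathbb E\xi=0$. If $\alpha=1$, assume $\mathbb E[\xi;|\xi|\le t]=o(\log t)$. Then, in probability,
$$\frac{\rho(X_n)}{(cn\log n)^{1/\alpha}}\longrightarrow\begin{cases}1,&\alpha<2,\\ \sqrt{1+1/\sqrt2},&\alpha=2.\end{cases}$$

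In particular, the theorem of [5] does not extend to the Gaussian domain of attraction by using the central limit normalization.

We prove a version that allows logarithmic corrections. Assume:

- **(H1)** $y\,\mathbb P(|\xi|^\alpha>y)\sim L(\log y)$, where $0<\alpha\le 2$ and $L$ is regularly varying of index $\beta>-1$.
- **(H2)** If $\alpha>1$, then $\mathbb E\xi=0$. If $\alpha=1$, then $\mathbb E[\xi;|\xi|\le t]=o(\log t\,L(\log t))$.

Put $\nu(dv)=(1+v)^\beta1_{v>-1}\,dv$, and define an operator on $C[0,1]$ by
$$Tf(h)=\int_0^1f(u)(1+u-h)^\beta\,du+1_{\alpha=2}\,f(0)\,\nu(-\infty,-h].$$
It is compact and maps nonzero nonnegative functions to strictly positive ones. By the Krein–Rutman theorem, $Tf=\Lambda f$ for some $\Lambda>0$ and some continuous $f>0$. We fix this $f$.

**Theorem 2.** Under (H1) and (H2), in probability,
$$\frac{\rho(X_n)^\alpha}{n\log n\,L(\log n)}\longrightarrow\Lambda .$$

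Theorem 1 is the case $L\equiv c$. There $f=1$ and $\Lambda=1$ if $\alpha<2$, while $f(h)=1+\sqrt2(1-h)$ and $\Lambda=1+1/\sqrt2$ if $\alpha=2$.

These theorems locate the edge. They do not identify the finer point process at the edge that [5] asks about.

**Method.** Barbe and McCormick [2], extending ideas of LePage–Woodroofe–Zinn and Csörgő–Horváth–Mason, split a heavy-tailed weighted sum into a central part and an extreme part. They treat the first by moments and the second through its few largest terms.

We apply this splitting at each multiplication of a vector by $X_n$. The extreme part produces the first term of $T$, and the central part produces the second. We then split one extreme entry from the whole matrix and use Montel's theorem to turn growth of vectors into an eigenvalue.

The upper bound uses the characteristic polynomial approach of [5]. Excluding heavy cycles is an idea from [4]. Following an $\ell^\alpha$ norm under heavy-tailed matrices goes back to [6]. We also use the cavity method and Lindley's queueing recursion.

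## 2. Preliminaries

Write $\ell=\log n$ and $A=X_n/(n\ell L(\ell))^{1/\alpha}$, and let $a$ be a generic entry of $A$. We must show $\rho(A)^\alpha\to\Lambda$. We view $A$ as a weighted complete digraph with loops. The weight $w(\pi)$ of a path or cycle is the product of its entries. "Whp" means with probability tending to one.

The *level* of $x\in\mathbb C$ is $v(x)=\ell^{-1}\log|x|^\alpha$. Karamata's theorem gives $\mathbb E[|\xi|^\alpha;|\xi|^\alpha\le y]\sim\log y\,L(\log y)/(\beta+1)$. Hence
$$\sup_{t\le2}\Big|n\,\mathbb E[|a|^\alpha;v(a)\le t]-\nu(-\infty,t]\Big|\to0.\tag{1}$$
Also, locally uniformly in $t>-1$,
$$\mathbb P(v(a)>t)=\big((1+t)^\beta+o(1)\big)\,n^{-1-t}/\ell.\tag{2}$$

Let $\tilde a=a$ when $v(a)\le2$. Otherwise let $\tilde a=0$ if $\alpha\le1$, and $\tilde a=\mathbb E[a\mid v(a)>2]$ if $\alpha>1$. The resulting matrix $\tilde A$ equals $A$ whp. By (1), (2) and Karamata's theorem,
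$$\mathbb E|\tilde a|^\alpha\le C/n,\qquad \mathbb E[|\tilde a|^\alpha;v(a)>2]=o(1/n),\qquad \mathbb E\tilde a=0\ \text{ if }\alpha>1.$$

The next lemma is a form of the von Bahr–Esseen inequality.

**Lemma 3.** For $1<s\le2$ let $R(u,w)=|u+w|^s-|u|^s-s|u|^{s-2}\operatorname{Re}(\bar uw)$, the last term being $0$ at $u=0$. Then $R\le13|w|^s$. If $D\ge2$ and $|w|\le|u|/D$, then $R\le2D^{s-2}|w|^s$. For every $Z\in L^s$,
$$\mathbb E|u+Z-\mathbb EZ|^s\le|u|^s+\sup_{u'}\mathbb ER(u',Z).$$

*Proof.* If $|w|\le|u|/2$, Taylor's formula gives $R\le2|u|^{s-2}|w|^2$. Otherwise bound the terms of $R$ separately. For the last claim take $u'=u-\mathbb EZ$. The left side equals $|u|^s-R(u',\mathbb EZ)+\mathbb ER(u',Z)$, and $R\ge0$ by convexity. ∎

Apply Lemma 3 one entry at a time, or use subadditivity when $\alpha\le1$. For any deterministic coefficients indexed by edge sets $E$, this gives
$$\mathbb E\Big|\sum_Ec_E\prod_{e\in E}\tilde A_e\Big|^\alpha\le\sum_E|c_E|^\alpha(C/n)^{|E|}.\tag{3}$$

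## 3. The lower bound

Fix $0<\theta<\theta_1<\theta_2<\Lambda$. By approximating $f$ from below, choose $\delta>0$ and a Lipschitz function $F\ge0$ on $[0,\infty)$ such that
$$F=0\text{ on }[1-\delta,\infty),\qquad F\le f\ \text{ and }\ TF\ge\theta_2f\ \text{ on }[0,1].$$
Set $\Phi(x)=|x|^\alpha F(v(x)^+)$. For $0<\tau<1/2$, separating the cases $|x-y|\le\tau|x|$ and $|x-y|>\tau|x|$ gives
$$\Phi(y)\ge\Phi(x)-C\tau|x|^\alpha-C\tau^{-\alpha}|x-y|^\alpha.\tag{4}$$
In this section, $k=\lceil(\log\ell)^2\rceil$ and $Q=e^{k^4}=n^{o(1)}$.

### 3.1 Splitting one row

**Lemma 4.** Let $(w_j)$ be at most $n$ deterministic numbers satisfying
$$\frac1n\sum_j|w_j|^\alpha\le Q,\qquad M:=\frac1n\sum_j\Phi(w_j)\ge\frac1Q.$$
Let $Z=\sum_j\tilde a_jw_j$, where the $\tilde a_j$ are independent copies of $\tilde a$. Uniformly in $(w_j)$, we have $\mathbb E\Phi(Z)\ge\theta_1M$ for large $n$, and $\mathbb P(|Z|^\alpha<M/\ell^2)\to0$.

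*Proof.* Put $y_j=\tilde a_jw_j$ and $J=\{j:Q^{-2}\le|w_j|^\alpha\le n^{1-\delta}\}$. Indices outside $J$ contribute $o(M)$ to $M$. For $j\in J$ we have $h_j:=v(w_j)^+=v(w_j)+o(1)$. Fix a small $\varepsilon>0$.

*Extreme part.* Let $E_j$ be the event that
$$|y_j|^\alpha\ge n^\varepsilon,\qquad|Z-y_j|^\alpha\le n^{\varepsilon/2},\qquad|y_i|^\alpha<n^\varepsilon\ \text{ for all }i\ne j.$$
These events are disjoint. The last two conditions are independent of $y_j$ and, by (3), have probability $1-O(Qn^{-\varepsilon/2})$. On $E_j$ we have $Z=(1+o(1))y_j$. So (1) and (4) give, for $j\in J$,
$$\mathbb E[\Phi(Z);E_j]\ge\frac{|w_j|^\alpha}n\Big(\int_\varepsilon^1F(u)(1+u-h_j)^\beta du-o(1)\Big).$$

*Central part, used only for $\alpha=2$.* Let $G_j=\{|y_j|^2>n^{\varepsilon/2}\}$ and $Z'=\sum_jy_j1_{G_j^c}$. The $y_j$ are centred and $\sum_j\mathbb E|y_j|^2\le CQ$. Therefore
$$\sum_j\mathbb P(G_j)\le CQn^{-\varepsilon/2},\qquad\sum_j|\mathbb Ey_j1_{G_j^c}|\le CQn^{-\varepsilon/4}.$$
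Independence gives $\mathbb E|Z'|^4\le CQ^2n^{\varepsilon/2}$ and $\mathbb E[|Z'|^2;G_j]\le CQ\,\mathbb P(G_j)$.

Let $E_*$ be the event that no $G_j$ occurs and $|Z'|^2\le n^\varepsilon$. It is disjoint from every $E_j$, and $Z=Z'$ on it. The preceding bounds give
$$\mathbb E[|Z|^2;E_*]\ge\sum_j\mathbb E[|y_j|^2;G_j^c]-CQ^2n^{-\varepsilon/2}.$$
For $j\in J$, the summand is at least $n^{-1}|w_j|^2(\nu(-\infty,-h_j]-o(1))$. On $E_*$ we have $\Phi(Z)\ge|Z|^2\min_{[0,\varepsilon]}F$.

*Combining the parts.* In all cases we obtain
$$\mathbb E\Phi(Z)\ge\frac1n\sum_{j\in J}|w_j|^\alpha\big(TF(h_j)-o_{\varepsilon\to0}(1)-o(1)\big)-CQ^2n^{-\varepsilon/2}.$$
Since $TF\ge\theta_2f$, $f\ge F$ and $\min f>0$, the first claim follows.

*Anticoncentration.* Let $t=(M/\ell^2)^{1/\alpha}$. For a real variable $Y$ put $\mathcal Q(Y)=\sup_x\mathbb P(x\le Y\le x+t)$. The Kolmogorov–Rogozin inequality [11] states that, for independent real $Y_j$,
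$$\mathcal Q\Big(\sum_jY_j\Big)\le C\Big(\sum_j(1-\mathcal Q(Y_j))\Big)^{-1/2}.$$
By (2), $\sum_{j\in J}\mathbb P(|y_j|>3t)\ge c\ell$ and $\max_{j\in J}\mathbb P(|y_j|>t)\to0$. Hence, either for $Y_j=\operatorname{Re}y_j$ or for $Y_j=\operatorname{Im}y_j$, we have $\sum_{j\in J}\mathbb P(|Y_j|>2t)\ge c\ell/2$.

An interval of length $t$ misses either $[-t,t]$ or $\{|x|>2t\}$. Thus $1-\mathcal Q(Y_j)\ge\mathbb P(|Y_j|>2t)$ for $j\in J$ and large $n$. It follows that $\mathbb P(|Z|<t)\le C\ell^{-1/2}$. ∎

### 3.2 Iteration

For $1\in U\subset[n]$ and $i\in U$, define
$$W_t^U(i)=n^{1/\alpha}(\tilde A_U^t)_{i1},\qquad M_t^U=\frac1n\sum_{i\in U\setminus\{1\}}\Phi(W_t^U(i)),\qquad P^U(z)=\det(I-z\tilde A_U),$$
where $\tilde A_U$ is the principal submatrix. Cramer's rule gives
$$\Psi_i^U(z):=P^U(z)\sum_{t\ge0}W_t^U(i)z^t=n^{1/\alpha}\sum_{\pi:i\to1}z^{|\pi|}w(\pi)P^{U\setminus\pi}(z).$$
Here $\pi$ runs over simple paths in $U$, weighted by $\tilde A$, and $|\pi|$ is its number of edges.

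On power series we use the submultiplicative norm $\|\sum c_tz^t\|=\sum|c_t|r^t$, with $r=e^{-k^2/\alpha}$.

Let $|U|\ge n/2$, let $S\subset U\setminus\{1\}$, and put $U'=U\setminus S$. The coefficient of $z^t$ contains at most $n^t$ monomials in $P^U$, and at most $tn^{t-1}$ in $\Psi_i^U$ when $i\ne1$. By symmetry, a fraction at most $Ct|S|/n$ of these monomials visit $S$ (or $S\setminus\{i\}$, in the case of $\Psi_i^U$). So (3) gives, for $j\in U\setminus\{1\}$ and $i\in S$,
$$\begin{gathered}\mathbb E\|P^U-1\|^\alpha\le Ce^{-k^2},\qquad\mathbb E\|\Psi_j^U\|^\alpha\le C,\qquad\mathbb E\|\Psi_1^U\|^\alpha\le Cn,\\ \mathbb E\|P^U-P^{U'}\|^\alpha+\mathbb E\|\Psi_i^U-\Psi_i^{U'\cup\{i\}}\|^\alpha\le C|S|/n.\end{gathered}\tag{5}$$
Decomposing a path by its first edge shows that, for $i\in S$,
$$Z_{i,t}:=\sum_{j\in U'}\tilde A_{ij}W_{t-1}^{U'}(j)=[z^t]\,\frac{\Psi_i^{U'\cup\{i\}}}{P^{U'}}.\tag{6}$$

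**Lemma 5.** There is $c_0>0$ such that $M_k^{[n]\setminus\{2\}}\ge c_0\theta^k$ whp.

*Proof.* Let $b=\lceil n^{1-\delta/2}\rceil$. Let $p_t$ be the maximum of $\mathbb P(M_t^U<c_0\theta^t)$ over sets $U\ni1$ with $|U|\ge n-1-(k-t)b$.

The summands of $M_1^U$ are i.i.d. and bounded by $Cn^{1-\delta}$. Their mean tends to $\int_0^1F(u)u^\beta du>0$. For small $c_0$, Chebyshev's inequality gives $p_1\le Cn^{-\delta}$.

Now let $2\le t\le k$ and $|S|=b$. Note that $\|P-1\|\le1/2$ implies $\|1/P\|\le2$, and that $r^{-\alpha t}\le e^{k^3}$. By (5), (6) and Markov's inequality, outside an event of probability $Ce^{-k^2}$,
$$\frac1n\sum_{j\in U'}|W^{U'}_{t-1}(j)|^\alpha\le Q,\quad\frac1b\sum_{i\in S}|Z_{i,t}|^\alpha\le Q,\quad\frac1b\sum_{i\in S}|W_t^U(i)-Z_{i,t}|^\alpha\le Qn^{-\delta/2}.\tag{7}$$

Condition on $\tilde A_{U'}$. Suppose that the first bound in (7) holds and that $M_{t-1}^{U'}\ge c_0\theta^{t-1}$. The variables $\Phi(Z_{i,t})$, $i\in S$, are then i.i.d. Their mean is at least $\theta_1c_0\theta^{t-1}$ by Lemma 4. Their second moment is at most $CQn^{1-\delta}$ by (3). So their average is within $n^{-\delta/8}$ of its mean, except with probability $CQn^{-\delta/4}$.

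Fix $\varepsilon>0$ with $(1-\varepsilon)^3\theta_1\ge\theta$. Use (7), use (4) with $\tau=n^{-\delta/8}$, and note that $\theta^t=n^{o(1)}$. We obtain
$$\frac1b\sum_{i\in S}\Phi(W_t^U(i))\ge(1-\varepsilon)\theta_1c_0\theta^{t-1},$$
except with probability $p_{t-1}+Ce^{-k^2}$.

If this inequality holds for a fraction at least $1-\varepsilon$ of the sets $S$, then averaging over $S$ gives $M_t^U\ge c_0\theta^t$. By Markov's inequality, $p_t\le(p_{t-1}+Ce^{-k^2})/\varepsilon$. Hence $p_k\le Ck\varepsilon^{-k}e^{-k^2}\to0$. ∎

### 3.3 One extreme entry forces an eigenvalue

Let $P^0$ be $\det(I-z\tilde A)$ with the $(1,2)$ entry set to zero. If that entry is instead set to $u(n/\ell)^{1/\alpha}$, the determinant is
$$P^0(z)\big(1-ug(z)\big),\qquad\text{where}\quad g(z)=\ell^{-1/\alpha}z\,\Psi_2^{[n]}(z)/P^0(z).\tag{8}$$
The rational function $g$ is independent of $A_{12}$. By (3) and the factor $\ell^{-1/\alpha}$, each fixed Taylor coefficient of $g$ tends to zero in probability.

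Take $U=[n]$ and $S=\{2\}$. The first bound of (7) holds whp for $t=k+1$ as well. Lemmas 4 and 5 then give $|Z_{2,k+1}|^\alpha\ge c_0\theta^k/\ell^2$ whp. As in (5), $\mathbb E\|P^0-P^{U'}\|^\alpha\le C/n$. Hence whp, replacing $P^{U'}$ by $P^0$ in (6) changes the coefficient by at most $n^{-1/\alpha+o(1)}$. Therefore
$$\big|[z^{k+2}]g\big|^\alpha\ge c\,\theta^k/\ell^3\quad\text{whp}.\tag{9}$$

**Lemma 6.** Given $0<r_1<r_2$, $D>1$ and $\gamma>0$, there is $m$ with the following property. Let $g$ be meromorphic in $|z|<r_2$, with $g(0)=0$ and $|[z^j]g|\le1/m$ for $j\le m$. Suppose $g$ omits $1/u_1,1/u_2,1/u_3$, where $1/D\le|u_i|\le D$ and $|u_i-u_j|\ge\gamma$ for $i\neq j$. Then $|g|\le1$ on $|z|\le r_1$.

*Proof.* Otherwise take a counterexample $g_m$ for each $m$. Along a subsequence, the omitted values converge to three distinct points. So the Möbius maps sending them to $0,1,\infty$ also converge.

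By Montel's theorem, the meromorphic functions omitting $0,1,\infty$ form a normal family. A further subsequence of $g_m$ therefore converges locally uniformly in the spherical metric. The limit vanishes at $0$ together with all its derivatives, so it is identically zero. This is a contradiction. ∎

Fix $r_2>r_1>\theta^{-1/\alpha}$, $D>1$ and $\gamma>0$. Let $\Omega_n$ be the event that $A_e=\tilde A_e$ for all $e\ne(1,2)$, that (9) holds, and that the coefficient hypothesis of Lemma 6 holds. This event is independent of $A_{12}$, and $\mathbb P(\Omega_n)\to1$.

Since $(\theta r_1^\alpha)^k/\ell^3\to\infty$, Cauchy's estimate and (9) rule out $|g|\le1$ on $|z|\le r_1$. If a value $u$ gives spectral radius at most $1/r_2$, then by (8), $g$ omits $1/u$ in $|z|<r_2$. (At a zero of $P^0$ in this disc, $g$ then has a pole.) So on $\Omega_n$, Lemma 6 shows that the set of such $u$ with $1/D\le|u|\le D$ is covered by two discs of radius $\gamma$.

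Write $u_{ij}=A_{ij}(\ell/n)^{1/\alpha}$. By (2), $n^2\,\mathbb P(|u_{12}|>t)\to2^\beta t^{-\alpha}$ locally uniformly in $t>0$. Conditioning on the other entries gives
$$\mathbb P\big(\rho(A)\le1/r_2,\ 1/D\le|u_{12}|\le D\big)\le(C_D\gamma+o(1))\,n^{-2}.$$
Sum this bound over all off-diagonal positions, and add the probability that no off-diagonal $|u_{ij}|$ lies in $[1/D,D]$. This yields
$$\limsup_n\mathbb P(\rho(A)\le1/r_2)\le C_D\gamma+\exp\big(-2^\beta(D^\alpha-D^{-\alpha})\big).$$
Let $\gamma\to0$ and then $D\to\infty$. Since $r_2^{-\alpha}$ can be taken arbitrarily close to $\Lambda$, the lower bound of Theorem 2 is proved.

## 4. The upper bound

Write
$$P_n(z)=\det(I-zA)=\sum_k(-z)^ke_k,\qquad\Delta=\{z:|z|^\alpha<1/\Lambda\}.$$
It suffices to show that $(P_n)$ is tight among holomorphic functions on $\Delta$, and that every limit in law is almost surely zero-free. Indeed, $P_n$ then has whp no zero in any given compact subset of $\Delta$.

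Fix $\lambda\in(\Lambda,\Lambda+1)$ and an integer $N\ge4$. Put
$$\eta=1/N,\qquad H=\{0,\dots,N\},\qquad s=\alpha(1+\kappa/\ell).$$
Here $\kappa=0$ if $\alpha=2$, and $\kappa$ is a large positive constant if $\alpha<2$. Note that $|x|^s=|x|^\alpha e^{\kappa v(x)}$.

### 4.1 Heights

Let $d(x)=\lfloor v(x)/\eta\rfloor-1$. Let $\mathcal G$ be the event that $\sum_e d(A_e)<0$ on every simple cycle and $\sum_e d(A_e)\le N$ on every simple path.

A violating cycle with $j$ edges has $|w|^\alpha\ge n^{j\eta}$. A violating path with $j$ edges has $|w|^\alpha\ge n^{1+j\eta}$. Markov's inequality for $\tilde A$ gives
$$\mathbb P(\mathcal G^c)\le o(1)+2\sum_{j\ge1}(Cn^{-\eta})^j\to0.$$

On $\mathcal G$, consider the recursion $h(i')=\max(0,h(i)+d(A_{ii'}))$ along the edges $i\to i'$ of a simple cycle. Because the total increment is negative, it has exactly one solution. Namely, $h(i)$ is the largest sum of $d$ over a possibly empty simple subpath ending at $i$. This solution takes values in $H$ and vanishes somewhere on the cycle.

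For $h,h'\in H$ define $a^{hh'}=a\,1\{\max(0,h+d(a))=h'\}$. On $\mathcal G$, for every permutation $\sigma$ of a set $S\subset[n]$,
$$\prod_{i\in S}A_{i\sigma(i)}=\sum_{h:S\to H}\ \prod_{i\in S}A_{i\sigma(i)}^{h(i)h(\sigma(i))}.\tag{10}$$
The sum may be restricted to *grounded* $h$, meaning those that vanish somewhere on each cycle of $\sigma$.

Define the bands $a^{(d)}=a1\{d(a)=d\}$ for $-N<d\le N$, and $a^{(-N)}=a1\{d(a)\le-N\}$. Then $a^{hh'}$ is the sum of the bands with $\max(0,h+d)=h'$. Put $m_d=\mathbb E|a^{(d)}|^s$. By (1), $nm_d$ has a positive limit.

If $\alpha\ge1$, let $\hat a^{(d)}=a^{(d)}-\mathbb Ea^{(d)}$ and $\mu_{hh'}=\mathbb Ea^{hh'}$. If $\alpha<1$, let $\hat a^{(d)}=a^{(d)}$ and $\mu_{hh'}=0$. For $\alpha\ge1$,
$$n|\mu_{hh'}|\le o(1)\,n^{(1-1/\alpha)(h-h')\eta}.\tag{11}$$
For $\alpha>1$ this follows from Karamata's bound $\mathbb E[|a|;v(a)\ge t]\le Cn^{-1-t(1-1/\alpha)}/\ell$ for fixed $t>-1$, using $\mathbb Ea=0$ when $h'=0$. For $\alpha=1$ it follows from (H2), which gives
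$$\sup_{x\le n^2}\big|\mathbb E[a;|a|\le x]\big|=o(1/n).\tag{12}$$

### 4.2 A moment inequality with constant one

**Lemma 7.** There is $\epsilon_n\to0$ such that, summing over edge sets $E$ with band labels $(d_e)$,
$$\mathbb E\Big|\sum_{E,(d_e)}c_{E,d}\prod_{e\in E}\hat A_e^{(d_e)}\Big|^s\le\sum_{E,(d_e)}|c_{E,d}|^s\prod_{e\in E}(1+\epsilon_n)m_{d_e}.$$

*Proof.* For $\alpha<1$ use subadditivity. Let $\alpha\ge1$. At most one band of an entry is nonzero, and $R$ is homogeneous. By Lemma 3 and induction on the entries, it suffices to prove
$$\sup_u\mathbb ER(u,a^{(d)})\le(1+o(1))m_d.$$
For $\alpha=2$ this is immediate, since $R(u,w)=|w|^2$. For $\alpha<2$, fix a large $D$ and split into three ranges.

- The range $|a|\le|u|/D$ contributes at most $2D^{s-2}m_d$.
- The range $|u|/D<|a|\le D|u|$ is an interval of levels of length $O(1/\ell)$. By (1) and $R\le13|w|^s$, it contributes $o(1/n)$, uniformly in $u$.
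- In the range $|a|>D|u|$, the term $|u+a|^s$ contributes at most $(1+1/D)^sm_d$. If $\alpha>1$, the linear term contributes at most $2D^{1-s}m_d$. If $\alpha=1$, it contributes $o(1/n)$ by (12), because $|u|^{s-1}\le e^{2\kappa}$ whenever this range meets the band.

Let $n\to\infty$ and then $D\to\infty$. ∎

Define a matrix indexed by $H$ by $K(h,h')=(1+\epsilon_n)\,n\,\mathbb E|a^{hh'}|^s$.

**Lemma 8.** Given $\omega\in(0,1)$, one can choose $\kappa$ and $N$ so that $K^j(h,h')\le C\lambda^j$ for all $j\ge1$ and all large $n$. If $\alpha<2$, one can also ensure $K^j(0,0)\le C_0\omega\lambda^{j-1}$, where $C_0=\max f/\min f$.

*Proof.* Consider the conjugate matrix $\bar K(h,h')=e^{\kappa\eta(h-h')}K(h,h')$. By (1), $\bar K(h,h')$ converges to the integral of
$$e^{\kappa(u-h'\eta)}(1+u-h\eta)^\beta\,1_{u>h\eta-1}$$
over $[(h'+1)\eta,(h'+2)\eta)$ if $h'\ge1$, and over $(-\infty,2\eta)$ if $h'=0$. Thus, up to errors that vanish uniformly in $h$ as $n\to\infty$ and then $N\to\infty$,
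$$\sum_{h'\ge1}\bar K(h,h')f(h'\eta)\approx\int_0^1f(u)(1+u-h\eta)^\beta du,\qquad\bar K(h,0)\approx\int_{h\eta-1}^0e^{\kappa u}(1+u-h\eta)^\beta du.$$
The last integral equals $\nu(-\infty,-h\eta]$ when $\kappa=0$. It tends to zero uniformly in $h$ as $\kappa\to\infty$.

We can therefore arrange that $\sum_{h'}\bar K(h,h')f(h'\eta)\le\lambda f(h\eta)$ for all $h$, and that $\bar K(h,0)\le\omega$ if $\alpha<2$. The row sums of $\bar K^j$ are then at most $C_0\lambda^j$. Both claims follow. ∎

### 4.3 Coefficient bounds

In (10), write each factor as $(A^{hh'}-\mu_{hh'})+\mu_{hh'}$. A *configuration* is a triple $(S,\sigma,h)$ together with a set of *marked* edges, at which $\mu$ is chosen. Its weight is the resulting product times $\operatorname{sgn}\sigma$.

**Lemma 9.** Fix $\lambda_1>\lambda$ and $q\ge0$. Let $\Sigma$ be the total weight of any deterministic family of configurations with $k$ vertices and $q$ marks. Uniformly in $k\ge 1$ and in the family,
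$$\mathbb E|\Sigma|^s\le C\lambda_1^k\quad(q=0),\qquad\mathbb E|\Sigma|^s\le o(1)\lambda_1^k\quad(q\ge1).$$
If $\alpha<2$, $q=0$ and all heights are grounded, then $\mathbb E|\Sigma|^s\le C_k\omega$, with $C_k$ independent of $\omega,\kappa,N$.

*Proof.* Expand the unmarked factors into bands. A monomial is a labelled graph with $k-q$ edges. It consists of $c$ cycles and $p\le q$ nontrivial paths, all vertex-disjoint. At most $(N+1)^{c+p}$ height functions on its vertices are compatible with its labels.

Fix such a graph and its heights, and suppose $q\ge1$. We may assume $\alpha\ge1$. Completing it to a configuration requires $q-p$ further vertices, their heights, and the marked edges. There are at most $Cn^{q-p}$ completions.

In each completion, the sum of $h-h'$ over the marked edges equals the sum of $h(\text{end})-h(\text{start})$ over the $p$ paths. This is at most $pN$. By (11), the total coefficient is at most
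$$o(1)\,n^{q-p}\,n^{-q}\,n^{p(1-1/\alpha)}=o(1)\,n^{-p/\alpha}.$$
Since $s\ge\alpha$, its $s$-th power is at most $o(1)n^{-p}$. When $q=0$, the coefficient has modulus at most $1$.

Now apply Lemma 7. Separating the height functions of one labelled graph costs a factor at most $(N+1)^{c+p}$, since $s\le2$. We then sum over vertices, labels and heights.

- A path with $j$ edges contributes at most $n\sum_{h,h'}K^j(h,h')\le Cn\lambda^j$. The factors $n$ cancel $n^{-p}$.
- A cycle with $j$ edges contributes at most $\operatorname{tr}K^j/j\le C\lambda^j/j$.

Dropping disjointness, we get
$$\lambda_1^{-k}\,\mathbb E|\Sigma|^s\le C\Big(1+C\sum_{j\ge1}(\lambda/\lambda_1)^j\Big)^q\exp\Big(C\sum_{j\ge1}\frac{(\lambda/\lambda_1)^j}j\Big),$$
with an extra factor $o(1)$ if $q\ge1$.

For the last claim, note that two distinct solutions of the height recursion on a cycle are strictly ordered at every vertex. So the labels admit at most one grounded height function, and no factor $N+1$ is lost. Each $j$-cycle contributes at most $K^j(0,0)\le C_0\omega(\Lambda+1)^{j-1}$. Summing over cycle types gives the claim. ∎

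**Tightness.** On $\mathcal G$, identity (10) gives
$$e_k=\sum_{|S|=k}\ \sum_{h:S\to H}\det\big[A_{ij}^{h(i)h(j)}\big]_{i,j\in S}.$$
Expand each determinant row by row into centred and mean parts. Two mean rows with the same height are identical, so all terms with more than $N+1$ marks cancel. Lemma 9 now gives $\mathbb E[|e_k|^s;\mathcal G]\le C\lambda_1^k$, uniformly in $k$.

For $\lambda_2>\lambda_1$, $t\ge1$ and large $n$, it follows that
$$\mathbb P\big(\mathcal G,\ \exists k:|e_k|>t\lambda_2^{k/\alpha}\big)\le Ct^{-\alpha}.$$
Since $\lambda_2>\Lambda$ is arbitrary, $(P_n)$ is tight on $\Delta$.

**Conclusion for $\alpha<2$.** Fix $k\ge1$ and use (10) with grounded heights only. There are at most $k$ marks, so Lemma 9 gives $\limsup_n\mathbb E[|e_k|^s;\mathcal G]\le C_k\omega$. As $\omega$ is arbitrary, $e_k\to0$ in probability. The only possible limit of $P_n$ is therefore the constant $1$. This proves Theorem 2 for $\alpha<2$.

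## 5. Zero-free limits when $\alpha=2$

**Lemma 10.** Let $\alpha=2$. For fixed $k$, with sums over simple cycles,
$$\operatorname{tr}A^k=k\sum_{|c|=k}w(c)+\frac k2\sum_{|c|=k/2}w(c)^2+o_{\mathbb P}(1).$$

*Proof.* We may work with $\tilde A$. Group closed walks by their shape, which is a strongly connected digraph $\Gamma$ with edge multiplicities $p_e$. A shape contributes
$$Z_\Gamma=\sum_{\phi}\prod_e\tilde A_{\phi(e)}^{p_e},$$
where $\phi$ runs over injections of its vertices into $[n]$. We must show $Z_\Gamma\to0$ in probability unless $\Gamma$ is a simple cycle traversed once or twice.

*Step 1: decoupling.* The inequality of de la Peña and Montgomery-Smith [7, Theorem 1] concerns sums $Z=\sum f_{i_1\dots i_m}(Y_{i_1},\dots,Y_{i_m})$ over distinct indices, with independent $Y_i$. It states that $\mathbb P(|Z|\ge t)\le C_m\mathbb P(C_m|Z'|\ge t)$, where $Z'$ uses an independent copy of $(Y_i)$ in each argument.

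So we may use an independent copy $A^{[e]}$ of $\tilde A$ for each edge $e$ of $\Gamma$. Put
$$B_{ij}=1/n+\sum_e|A^{[e]}_{ij}|^2.$$
Let $\mathcal I(i)$ be the total $B$-weight of simple cycles through $i$ of length at most $2k$. Then $\mathbb E\sum_i\mathcal I(i)\le C$.

*Step 2: reduction to $\max_i\mathcal I(i)$.* Condition on the copies with $p_e\ge2$. The other copies are centred, with variance at most $C/n$. Thus the conditional second moment of $Z'_\Gamma$ is at most
$$C\sum_{\phi,\phi'}\prod_eB_{\phi(e)}^{p_e/2}B_{\phi'(e)}^{p_e/2},$$
summed over pairs that agree on every edge with $p_e=1$.

Group these pairs by the shape of their union. On the union, the exponents form a circulation that is at least $1$ on every edge. Some vertex $x_*$ has total outflow $1+\gamma$ with $\gamma>0$. Indeed, either $\Gamma$ has a vertex with two outgoing edges, or $\Gamma$ is a cycle traversed at least three times.

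Write the circulation as $\sum_c\vartheta_c1_c$ over simple cycles, with $\vartheta_c>0$. At every vertex, the cycles through it have $\sum\vartheta_c\ge1$. Under this condition, Hölder's inequality gives
$$\sum_i\prod_cf_c(i)^{\vartheta_c}\le\prod_c\Big(\sum_if_c(i)\Big)^{\vartheta_c}\qquad(f_c\ge0).$$
Require injectivity only within each cycle, and apply this inequality successively at every vertex other than $x_*$. The contribution of the union shape is at most
$$\Big(\sum_i\mathcal I(i)^{1+\gamma}\Big)\Big(1+\sum_i\mathcal I(i)\Big)^{C}.$$
It remains to show that $\max_i\mathcal I(i)\to0$ in probability.

*Step 3: the maximum.* Uniformly in $x>0$,
$$\mathbb E\min(1,x^2|\tilde a|^4)=o(1)\,x/n.$$
To see this, note that the integrand is at most $x|\tilde a|^2/D$ unless $x|\tilde a|^2\in[1/D,D]$. That range contributes $o(x/n)$ by (1) and the bounds on $\tilde a$.

Use also $\min(1,\sum y_j)\le\sum\min(1,y_j)$ for $y_j\ge0$. For independent entries $B_j$ and constants $c_j\ge0$ with sum $\varsigma$, we obtain
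$$\mathbb E\min\Big(1,\Big(\sum_jc_jB_j\Big)^2\Big)\le C(\varsigma/n)^2+o(1)\,\varsigma/n.\tag{13}$$

Let $u(i)$ be the total $B$-weight of simple paths ending at $i$ with at most $2k$ edges, including the trivial path. Then $\mathbb Eu(i)\le C$.

We have $(u(i)-1)/n=\sum_jc_jB_{ji}$, where the $c_j$ are independent of column $i$ and $\varsigma\le n^{-1}\sum_ju(j)$. For fixed $\varepsilon\in(0,1)$ and $D$, (13) gives
$$\mathbb P\Big(u(i)>1+\varepsilon n,\ \sum_ju(j)\le Dn\Big)=o(1/n).$$
Hence $\max_iu(i)/n\to0$ in probability.

Similarly, $\mathcal I(i)=\sum_jc_jB_{ij}$, where now the $c_j$ are independent of row $i$ and $\varsigma\le u(i)$. By (13),
$$\mathbb P\big(\mathcal I(i)>\varepsilon,\ u(i)\le\varepsilon'n\big)\le\varepsilon^{-2}(C\varepsilon'+o(1))/n.$$
Sum over $i$, let $n\to\infty$, and then let $\varepsilon'\to0$. ∎

Let $P_\infty$ be a subsequential limit in law of $P_n$. By Newton's identities, the traces $\operatorname{tr}A^k$ converge jointly with $P_n$ to variables $t_k$, and near zero
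$$P_\infty(z)=\exp\Big(-\sum_kt_kz^k/k\Big).$$

Apply (10) and Lemma 9 to the family of single cycles. For fixed $k$, the marked terms vanish in the limit. With $C$ independent of $k$,
$$\limsup_n\mathbb E\Big[\Big|\sum_{|c|=k}w(c)\Big|^2;\mathcal G\Big]\le C\lambda_1^k.$$
Uniqueness of the heights on $\mathcal G$ also gives
$$\mathbb E\Big[\sum_{|c|=j}|w(c)|^2;\mathcal G\Big]\le\operatorname{tr}K^j/j\le C\lambda^j/j.$$
For $\lambda_2>\lambda_1$, Lemma 10 therefore yields
$$\mathbb P(|t_k|>\lambda_2^{k/2})\le Ck^2(\lambda_1/\lambda_2)^k+C(\lambda/\lambda_2)^{k/2}.$$
These probabilities are summable in $k$, and $\lambda_2>\Lambda$ is arbitrary. By Borel–Cantelli, $\sum_kt_kz^k/k$ converges throughout $\Delta$ almost surely. Thus $P_\infty$ is the exponential of a holomorphic function on $\Delta$ and has no zeros there. This completes the proof of Theorem 2. ∎
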